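\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sep}{\mathcal{S}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Topological invariance of the projective holonomy]{Topological invariance of the projective holonomy for germs of holomorphic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that topologically equivalent germs of holomorphic foliations in $(\C^2,0)$ have topologically conjugate projective holonomy representations. Nothing is assumed about the regularity of the equivalence or about the reduction of singularities, which may contain saddle-nodes. This answers the question of Cerveau and Sad for arbitrary germs.
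\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a germ of holomorphic foliation with an isolated singularity at $0\in\C^2$. Blow up the origin once and suppose that the exceptional line $E_1$ is invariant; $\F$ is then called \emph{non-1-dicritical}. The complement $E_1^*$ of the singular points in $E_1$ is a leaf, and its holonomy
\[
H_\F:\pi_1(E_1^*)\to\operatorname{Diff}(\C,0)
\]
is the \emph{projective holonomy representation}. A \emph{topological equivalence} between two germs is a germ of orientation preserving homeomorphism of $(\C^2,0)$ taking leaves to leaves. Such a map need not extend to $E_1$. Nevertheless, Cerveau and Sad \cite{CeS} conjectured in 1986 that $H_\F$ is a topological invariant of generalized curves, that is, of germs without saddle-nodes in their reduction \cite{CLS}. They proved this for topologically trivial deformations of generic germs. Mar\'{\i}n \cite{Ma} treated generic germs reduced by one blow up, and Mar\'{\i}n and Mattei \cite{MM2} treated generic generalized curves. Further results are in \cite{ORV1,MM3,R1}, and \cite{MMS} is a survey.

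The case with saddle-nodes is recorded as unsettled by Rosas \cite{R2}. He solves it under two hypotheses: the equivalence is bilipschitz, and through each singular point of $E_1$ there passes a separatrix other than $E_1$. Without the second hypothesis a singular point of $E_1$ may leave no trace on the separatrix set. This happens for a Poincar\'e--Dulac point, or for a saddle-node whose weak separatrix diverges. Moreover, the method of Mar\'{\i}n and Mattei rests on the incompressibility of the leaves in the complement of the separatrices \cite{MM1}, and Teyssier \cite{Te} has shown that saddle-nodes can destroy this property.

Our main result needs none of these hypotheses.

\begin{thm}\label{main}
Let $\F$ and $\F'$ be topologically equivalent germs with isolated singularities at $0\in\C^2$, and suppose that $\F$ is non-1-dicritical. Then so is $\F'$, and there are a homeomorphism $F:E_1^*\to E_1'^*$ and a germ of homeomorphism $\psi$ of $(\C,0)$ such that
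\[
\psi\circ H_\F(g)=H_{\F'}(F_*g)\circ\psi\qquad\text{for all }g\in\pi_1(E_1^*).
\]
\end{thm}

The proof also reaches other components of the exceptional divisor of the reduction. An invariant component that lies in no dead branch is naturally an orbifold, with a cone point at each dead branch attached to it (see Section \ref{strings}). Its holonomy factors through the orbifold fundamental group. We call the component \emph{hyperbolic} if this orbifold has negative Euler characteristic.

\begin{thm}\label{second}
A topological equivalence between two germs with isolated singularities, dicritical or not, induces a bijection between the hyperbolic components of their reductions. Corresponding components have topologically conjugate holonomy representations, and the isomorphism of fundamental groups is induced by a homeomorphism of orbifolds.
\end{thm}

\begin{cor}\label{rigid}
In Theorem \ref{main}, suppose that the image of $H_\F$ is not solvable and that the equivalence preserves the orientation of the leaves. Then $\psi$ is holomorphic, and the Camacho--Sad indices along $E_1$ and $E_1'$ agree at corresponding points.
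\end{cor}

\section{Itinerary and some remarks}\label{itinerary}

Let $h$ be the equivalence. Objects attached to $\F'$ carry a prime. After composing with complex conjugation if necessary, we assume that $h$ preserves the orientation of the leaves, and hence the transverse orientation. It takes convergent separatrices to convergent separatrices \cite{CLS} and preserves their multiplicities and intersection numbers \cite{Bu,Za}. A germ is 1-dicritical exactly when it has infinitely many smooth, pairwise transverse separatrices, so this property is invariant.

Represent $\F$ by a vector field on a small ball $B$. We use the minimal reduction of singularities among those that begin by blowing up the origin. Its exceptional divisor $E$ contains the strict transform of $E_1$, again written $E_1$. The non-invariant (\emph{dicritical}) components are disjoint and everywhere transverse to the foliation.

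Fix a finite set $\Sep$ of convergent separatrices such that $\Sep$ and $\Sep'=h(\Sep)$ contain all those passing through singular points of the two reductions. Let $K$ be a union of closed discs around the origin, one in each member of $\Sep$, contained in a ball that $h$ maps into $B'$. Put
\[
K'=h(K),\qquad Z=E\cup K,\qquad Z'=E'\cup K'.
\]
Unless we say otherwise, paths and homotopies lie in leaves of $B\setminus\{0\}$, and homotopies fix the ends. Two facts are used throughout.

\begin{itemize}
\item[(F1)] $Z$ has a basis of neighborhoods $V$ such that a null-homotopic loop contained in $V$ is null-homotopic in $V$.
\item[(F2)] A loop that is a uniform limit of null-homotopic loops is null-homotopic.
\end{itemize}

For (F1), note that $K$ is holomorphically convex, so it has a basis of neighborhoods $\{u<0\}$ with $u$ plurisubharmonic on $B$. Lift the loop to the universal cover of its leaf, which is a plane, and apply the maximum principle to the bounded components of the complement. In particular, $h$ and $h^{-1}$ respect homotopy between paths close to $Z$ and $Z'$. Fact (F2) is Ilyashenko's theorem that, for a holomorphic vector field on a Stein manifold, the universal covers of the leaves through a transversal form a Hausdorff manifold \cite{Il1,Il2}.

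A \emph{family} is a family of homotopy classes of paths that is locally represented by continuously varying paths. From (F2) we get an \emph{identity principle}. Suppose two families over a connected space have the same initial points, and final points in the same transversal. If they agree for one parameter, they agree for all.

Let $\{y=0\}$ be an invariant curve of $Z$ in a chart. A \emph{tube} around it is the germ of $\{|x|=r,\ y\ne0\}$ along its \emph{core} $\{|x|=r,\ y=0\}$. The leaves cut the tube along \emph{orbits}, which are transverse to the \emph{fibers} $\{x=\text{const}\}$. Fibers are germs of punctured discs. A family over a tube or a punctured disc is \emph{deep} if its members can be represented in any given neighborhood of $Z$ once the parameter is close enough to the core or the puncture.

A \emph{matching} between two tubes, or two fibers, of $\F$ and $\F'$ is a germ of homeomorphism $\phi$ between them, together with a deep family $\eta_x$ of paths from $h(x)$ to $\phi(x)$. It preserves orbits and the transverse orientation, and its inverse is a matching for $h^{-1}$. If a path $\gamma$ joins points $x,y$ of matched sets, its \emph{image} is $\eta_x^{-1}\cdot h(\gamma)\cdot\eta_y$.

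\begin{rem}\label{suspension}
Suppose that two fibers are matched and that the image of one turn along an orbit is one turn along an orbit. Then the matching extends, by suspension, to the tubes.
\end{rem}

We first match the tubes around a separatrix and its image, and then propagate the matching along the divisor until we reach $E_1$. Section \ref{strings} describes the routes along which this can be done, and Section \ref{local} collects local facts. There are two real steps: crossing a saddle-node (Section \ref{crosssn}) and crossing a hyperbolic component (Section \ref{crosshyp}). Both use Proposition \ref{key}, which takes the place of incompressibility. It is stated in Section \ref{adapted} and proved in Section \ref{walls}. The theorems are proved in Section \ref{proofs}.

\section{Strings and routes}\label{strings}

A singular point of the reduction is a saddle-node, a \emph{node} (its Camacho--Sad indices are positive) or a \emph{saddle}. The last name covers all remaining cases, including non-real indices. The index of a saddle-node along its strong separatrix is zero.

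An \emph{outgoing path} is a path without backtracking in the dual tree of $Z$ that runs through invariant curves and ends at a member of $\Sep$. It may cross only saddles and saddle-nodes, the latter from the weak to the strong separatrix. The next lemma is a known refinement of the separatrix theorem \cite{CaS,ORV2,CR}.

\begin{lem}\label{outgoing}
An outgoing path starts from every invariant component of $E$.
\end{lem}

\begin{proof}
Let $p$ be a singular point of an invariant component $D$. Let $c(D,p)$ be the increase of $D^2$ when the branch of the invariant part of $E$ attached at $p$ is contracted, or $0$ if there is no such branch. Call $p$ good for $D$ if $\re\CS(D,p)+c(D,p)<0$. By the index formula and negative definiteness, these numbers add up to $D^2+\sum_pc(D,p)<0$. So a good point $p$ exists. It is a saddle, or a saddle-node with $D$ as weak separatrix. If $p$ is not a corner, we are done.

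If $p=D\cap D_1$, then $c(D,p)=1/a$ with $a=-D_1^2-\sum_{q\ne p}c(D_1,q)>0$. From $|\CS(D,p)|>1/a$ we get $|\CS(D_1,p)|<a$, and hence
\[
\sum_{q\neq p}\bigl(\re\CS(D_1,q)+c(D_1,q)\bigr)=-a-\re\CS(D_1,p)<0 .
\]
So $D_1$ has a good point other than $p$, and we continue.
\end{proof}

\subsection{Components}
The \emph{marked points} of an invariant component are its singular points and its intersections with dicritical components. A \emph{dead branch} attached to $D_{r+1}$ is a chain $D_1,\dots,D_r$ of invariant components whose only marked points are the corners $D_i\cap D_{i+1}$, $1\le i\le r$, none of them a saddle-node.

The holonomy of $D_1$ is trivial. By \cite{MaMo} and induction, the corners are linear resonant saddles and the leaves near the branch are discs. Their boundaries turn $w$ times around the attaching point, where $w$ is the absolute value of the determinant of the branch. A branch with $w=1$ would contract to a regular point, so $w\ge2$ by minimality. In particular no dead branch is attached to $E_1$. Since $E$ is unimodular, dead branches attached to the same component have coprime orders $w$.

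Let $D$ be an invariant component that lies in no dead branch. We regard the attaching points of dead branches as cone points of order $w$, and the other marked points as \emph{punctures}. By Lemma \ref{outgoing}, every maximal dead branch is attached to such a $D$, and every such $D$ has a puncture. If $D$ is not hyperbolic, there are two possibilities:
\begin{itemize}
\item $D$ is \emph{annular}: it has two punctures and no cone point;
\item $D$ is a \emph{cap}: it has one puncture and at most one cone point.
\end{itemize}
The puncture of a cap is a saddle-node having the cap as weak separatrix. Indeed, if it were a corner saddle, $D$ would lie in a dead branch. If it were any other saddle, $\F$ would have a first integral with discs as Milnor fibers, and would be regular.

Thus $E_1$ is annular if it has two singular points after the first blow up, and hyperbolic if it has more.

\subsection{Strings}
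At each puncture, and at each point where a member of $\Sep$ meets $E$, fix a small closed bidisc, called a \emph{chart}, in which $Z$ is a union of axes. The boundary of the chart contains one tube around each invariant axis in $Z$. From now on we use only these tubes. Along an annular component we fix a product neighborhood between its two tubes. Along a member of $\Sep$ we fix one that goes from its tube to beyond $K$. We call these neighborhoods \emph{collars}.

At a saddle, a suitable complex multiple of the vector field has a real flow along which $|x|$ decreases and $|y|$ increases. This flow carries one tube onto the other along a deep family. Lifting radial segments does the same for the two tubes of an annular component. We call these maps \emph{transports}. A \emph{string} is a maximal sequence of tubes linked by transports. We identify the tubes of a string, so we may speak of matched strings. Each of the two ends of a string is of one of the following kinds:
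\begin{itemize}
\item \emph{free}, \emph{hyperbolic} or \emph{cap}, if the string stops on a member of $\Sep$, a hyperbolic component or a cap;
\item \emph{nodal}, if it stops at a node or at a dicritical component;
\item \emph{weak} or \emph{strong}, if it stops at a saddle-node and its last tube surrounds the weak or the strong separatrix.
\end{itemize}
A string with a cap end consists of a single tube, and its other end is weak.

When a string is given a direction, we orient its orbits as the boundary of the part of the leaf lying ahead. Let $e_0,\dots,e_q\in H_1\cong\mathbb Z^2$ be the classes of the fibers of the successive curves carrying its tubes. If the string stops at a chart, let $e_{q+1}$ be the class of a positive loop around the other axis of that chart. Normalize the intersection form by $\det(e_i,e_{i+1})=1$. By negative definiteness, $\det(e_0,e_i)>0$ for $i>0$. So
\[
e_0<e_1<\cdots
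\]
in the angular order of the half-plane that starts at $e_0$. On a tube with fiber class $e$, the angle along the core that increases along the orbits has cohomology class $\det(e,\cdot)$. A matching that preserves oriented orbits preserves the orientation of the tubes, and hence $\det$.

\subsection{Routes}
A \emph{route} from $S\in\Sep$ is a sequence of directed strings $\T_1,\dots,\T_n$ in which $\T_1$ begins with the tube around $S$. Each passage from $\T_i$ to $\T_{i+1}$ is of one of two kinds:
\begin{itemize}
\item it crosses a hyperbolic component, between two different punctures;
\item it crosses a saddle-node from the strong to the weak separatrix, and the latter lies in $E$.
\end{itemize}
An outgoing path, read backwards, determines a route. The \emph{initial class} of a directed string is $e_0$. Its \emph{terminal class} is $e_q$ if its last end is hyperbolic, and $e_{q+1}$ if that end is strong.

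Routes $(\T_i)$ from $S$ and $(\T_i')$ from $S'=h(S)$ \emph{correspond} if their passages are of the same kinds and there are matchings $\T_i\to\T_i'$ with the following properties.
\begin{itemize}
\item[(R1)] They preserve oriented orbits, initial classes and, for $i<n$, terminal classes.
\item[(R2)] Every point of $\T_n$ close to the core is joined to the tube around $S$ by a path close to $Z$ that follows the first route backwards, and whose image follows the second route backwards.
\end{itemize}

The routes of length one from $S$ and $S'$ correspond. To see this, take a fiber $\Sigma$ of the tube around $S$. Project $h(\Sigma)$ along the leaves to a holomorphic transversal, and carry it along a path in $K'\setminus\{0\}$ to a fiber of the tube around $S'$. The image under $h$ of the first core is homotopic in $K'\setminus\{0\}$ to the second core, so Remark \ref{suspension} applies.

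\section{Saddle-nodes and corridors}\label{local}

The following picture is classical \cite{MR}. At a saddle-node we use Dulac's coordinates, in which the foliation is given by
\[
x^{k+1}\partial_x+\bigl(y+b(x,y)\bigr)\partial_y,\qquad b=O(x^k).
\]
If the weak separatrix converges, we take it to be $\{y=0\}$. With $t=-1/(kx^k)$, the leaves satisfy $dy/dt=y+O(1/t)$. The chart is $\{|t|\ge R,\ |y|\le\rho\}$, where $t$ ranges over the $k$ closed sectors
\[
V_j=\{|t|\geq R,\ 2\pi j\le\arg t\le2\pi(j+1)\},\qquad j\in\mathbb Z/k .
\]
In the convergent case we choose $R$, and then $\rho$, so that the coordinates are valid and $|b/y|\le1/2$ for $|y|\le e^{\pi R}\rho$. A path along which $\im t$ is constant is called \emph{horizontal}.

Near the core of the strong tube $T=\{|y|=\rho\}$, horizontal paths going left enter the chart, and the orbits satisfy
\[
dt=i\bigl(1+O(1/t)\bigr)\,d\arg y .
\]
So the orbits are almost vertical, and none is closed. An orbit through a point with $t$ real and $|t|$ large is complete and stays close to the core. We call it a \emph{left} or \emph{right orbit}, according as $t<0$ or $t>0$.

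Fix a large $M$ and let $P_j^{\pm}$ be the cylinder $T\cap\{t\in V_j,\ \im t=\pm M\}$. These $2k$ cylinders parametrize the germs of half-orbits converging to the core. Their homology is generated by the class $\sigma$ of a positive circle $\{t=\text{const}\}$, which is the terminal class of a string ending at $T$. Left orbits join the left ends of $P_j^-$ and $P_j^+$. Right orbits join the right ends of $P_{j-1}^-$ and $P_j^+$.

\begin{rem}\label{halfplane}
The horizontal paths going left from a left orbit sweep out a closed half-plane, which is the whole leaf of the chart through that orbit. Now take the transport of a left orbit to any tube of the string. A path that starts on it and stays in the charts and collars of the string, including this chart, cannot pass the saddle-node. If the path returns to the same tube, it is homotopic to a segment of the orbit.
\end{rem}

For $p\in P_j^+$ define a path $L_p$ as follows. Go left until $\re t$ is very negative, so that $y$ is very small. Go down to $\im t=-M$, and then go right until $P_j^-$ is reached. Distinct solutions move apart exponentially as we go right, so the last step fails for at most one $p$. In the convergent case it never fails. The $L_p$ form a family that is uniformly close to $Z$ when $M$ is large. For $p$ near the left end of $P_j^+$, the path $L_p$ is homotopic to a segment of a left orbit.

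The next lemma uses the contraction argument of \cite{Te}.

\begin{lem}\label{sector}
Suppose that the weak separatrix converges. A path in the chart that projects to a loop in one sector $V_j$ is closed and null-homotopic.
\end{lem}

\begin{proof}
Move each point of $V_j$ to the left, letting it slide along the circle $|t|=R$ while that circle blocks it. This deformation of $V_j$ is continuous. Along its lift, $|y|$ is multiplied by at most $e^{\pi R}$ during the sliding, and otherwise decreases exponentially. So the path can be deformed until it lies over a rectangle of fixed size, with $|y|$ arbitrarily small. There the leaves are graphs over the rectangle.
\end{proof}

Let $T$ be any tube. Choose a side on which the end of its string is neither strong nor a cap. Follow $Z$ on that side until a free, hyperbolic or nodal end is met. All saddle-nodes on the way are crossed from weak to strong, because after the first one we are following an outgoing path. The union of the charts and collars on the way, with $Z$ removed, is the \emph{corridor} of $T$ on that side. Its inclusion of $T$ is a homotopy equivalence.

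\begin{lem}\label{push}
A path in the corridor that has its ends in $T$ and is close enough to $Z$ is homotopic to an orbit segment of $T$, as close to the core as we wish. The two paths are also homotopic as ordinary paths in the corridor.
\end{lem}

\begin{proof}
We remove the path from the charts and collars one at a time, beginning with the farthest. Each excursion into the piece is replaced by an orbit segment, close to the core, in the tube through which it entered. At a saddle or in a collar we use the trajectories that define the transport. At a node, which is linear, and at a dicritical component, we lift radial segments.

At a saddle-node, cut the excursion where it crosses the rays $\arg t=2\pi j$. Join each cutting point to the weak tube by a horizontal path going left. This path arrives close to the core, since either $|y|$ was small or $t$ was large. By Lemma \ref{sector}, each resulting piece is homotopic to the lift of an arc of $|t|=R$.
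\end{proof}

\section{Adapted neighborhoods}\label{adapted}

As in \cite{MM1}, we cut a neighborhood of $Z$ into blocks. We will use only the topology of the leaves, and not the fundamental group of the complement of $Z$.

For a hyperbolic component $D$, let $O_D$ be the compact orbifold bounded by the cores of its tubes, and let $\widetilde O_D$ be its universal cover. Extend the fibers of the tubes to a transverse disc bundle away from the cone points. A path $c$ in $O_D$ has a lift $c_s$ starting at any point $s$ close to $D$ in the initial fiber. For $s$ close to $D$, the class of $c_s$ depends only on the orbifold homotopy class of $c$.

Choose an outgoing path from $D$. The boundary circle of $O_D$ through which it leaves is the \emph{exit}. Cut off each other boundary circle, and each cone point, by an arc with both ends on the exit. These disjoint arcs, and all their lifts, are called \emph{bars}. Cut each resulting annulus along one more arc. Then $O_D$ is divided into \emph{tiles}, which are discs with at most one cone point. The tiles of $\widetilde O_D$ form a tree. Since $D$ is hyperbolic, each cutting arc joins two distinct boundary lines. So the tiles along a boundary line form a line in that tree.

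Over a tile, the leaves close to $E$ are discs, which we call \emph{plaques}. Over a cone point a plaque includes its disc along the dead branch. The plaques are the level sets of a holomorphic function vanishing on $E$, whose modulus we call the \emph{height}. Over a cutting arc we use the larger height of the two adjacent plaques.

Let $N$ be the set of points of height less than $\varepsilon$, over all the $O_D$ and their dead branches. Let $W$ be a thin neighborhood of the rest of $Z$. It lies on the other side of the boundary tubes of $N$ and meets them in the same points as $N$. For small $\varepsilon$, the set $U=N\cup W$ is open. We call it an \emph{adapted neighborhood}. These sets form a neighborhood basis of $Z$, and we always take them small. In particular, no leaf of $W$ passes from one tube of a node to the other.

\begin{lem}\label{tree}
Let $\widetilde L$ be the universal cover of a leaf of $U\setminus E$.
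\begin{enumerate}
\item[(a)] The boundary tubes of $N$ cut $\widetilde L$ along properly embedded lines. The resulting \emph{$N$-pieces} and \emph{$W$-pieces} are universal covers of leaves of $N$ and $W$, and they form a tree.
\item[(b)] Each $N$-piece develops injectively onto a subtree of tiles of some $\widetilde O_D$. Distinct boundary lines go into distinct boundary lines.
\item[(c)] A string has null-homotopic closed orbits arbitrarily close to the core if and only if it has a cap end.
\end{enumerate}
\end{lem}

\begin{proof}
A leaf of $N$ is a union of whole plaques glued along whole arcs. So its universal cover maps to the tree of tiles locally injectively, hence injectively. A subtree meets a line in a connected set. This gives the properties in (b), and shows that no boundary circle bounds a disc in $N$.

A string with a strong end has no closed orbits near the core. If a string has no strong end and no cap end, a leaf of $W$ through it stays in its corridors, where a closed orbit is essential. Thus no boundary circle bounds a disc in $W$ either. Van Kampen's theorem gives (a), and with (F1) we obtain the ``only if'' part of (c). The converse holds because the leaves along a cap are discs.
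\end{proof}

A family over a punctured disc is \emph{transverse} if its initial point, projected along the leaves to a local transversal, is a local homeomorphism of the parameter. If a deep transverse family has an end in a fiber, that end is a germ of finite covering of the fiber.

\begin{prop}\label{key}
Let $U=N\cup W$ be an adapted neighborhood.
\begin{enumerate}
\item[(a)] There is a neighborhood $V$ of $Z$ with the following property. In a family of paths of $V$ with ends in tubes, parametrized by a connected manifold, either all members are homotopic into $W$ or none is.
\item[(b)] Let $\gamma_s$ be a deep transverse family with ends in tubes, not homotopic into $W$. Then, near the puncture,
\[
\gamma_s=\alpha_s\cdot c_{\chi(s)}\cdot\beta_s .
\]
Here $c$ is a fixed path in some $O_D$ with ends on the boundary, $\chi$ is a finite covering of the initial fiber of $c$, and $\alpha_s,\beta_s$ are deep families homotopic into $W$.
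\item[(c)] Suppose that a deep transverse family has its ends in two fibers of boundary tubes of $N$. Then, near the puncture, it consists of lifts of one fixed path in some $O_D$.
\end{enumerate}
\end{prop}

\begin{rem}\label{loops}
Suppose that a family over a circle is homotopic into $W$. By Lemma \ref{tree}(a), its members determine unique classes in the leaves of $W$, and these vary continuously. Hence the loops traced by the two ends are freely homotopic in $W\setminus Z$.
\end{rem}

\section{Crossing a saddle-node}\label{crosssn}

\begin{lem}\label{strong}
Let $\phi:\T\to\T'$ be a matching of strings. If $\T$ has a strong end, then so does $\T'$, and $\phi_*\sigma=\pm\sigma'$.
\end{lem}

\begin{proof}
Suppose that $\T'$ has no strong end. By Lemma \ref{tree}(c) it has no cap end. Fix a representative $T=\{|t|>R_1,\ |y|=\rho\}$ of the strong tube on which $\phi$ is defined, with values in a tube $T'$. By Lemma \ref{push}, we can choose $U'$ so thin that every path in $W'$ with ends in $T'$ is homotopic to an orbit segment of $\phi(T)$.

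Take $M$ so large that the images of the paths $L_p$ lie in the neighborhood $V'$ of Proposition \ref{key}(a). For $p$ near the left end of $P_j^+$, the image is homotopic to an orbit segment in $W'$. The parameter space is a cylinder minus at most one point, so it is connected. Hence all the images are homotopic into $W'$, and the two ends of every $L_p$ lie on one orbit of $T$. This is false: for an open set of $p$, the orbit followed downwards leaves $T$ through $|t|=R_1$ while $\im t>0$.

So we may regard $\phi$ as a map between strong tubes. It induces a homeomorphism between the spaces of half-orbits converging to the core. Thus it takes cylinders to cylinders, and $\sigma$ to $\pm\sigma'$.
\end{proof}

\begin{prop}\label{stepA}
Suppose that two routes correspond and that $\T_n$ has a strong end at a saddle-node whose weak separatrix lies in $E$. Then the same holds for $\T_n'$, and the routes prolonged across these saddle-nodes correspond.
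\end{prop}

\begin{proof}
The first end of a string in a route is never strong. So, by Lemma \ref{strong}, the last end of $\T_n'$ is strong.

For a loop $v$, let $\ell(v)$ be the winding number along $v$ of a reduced equation of $S$, and define $\ell$ in the same way for $S'$. Matchings preserve $\ell$. The class $\sigma$ bounds a disc transverse to $E$, which blows down to a curve through the origin. So $\ell(\sigma)>0$. The class $\sigma'$ bounds a holomorphic disc too, so $\ell(\sigma')\ge0$. Therefore
\[
\phi_*\sigma=\sigma',\qquad \ell(\sigma')>0 .
\]
The weak separatrix of the saddle-node of $\F'$ is not $S'$, since the route does not backtrack. If it were not in $E'$, the disc bounded by $\sigma'$ would miss $E'\cup S'$, and $\ell(\sigma')$ would vanish. So it lies in $E'$ and converges.

The homeomorphisms that $\phi$ induces between cylinders preserve the signs $\pm$, the transverse orientation and the class $\sigma$. Hence they take left ends to left ends and right ends to right ends. Left and right orbits link the cylinders cyclically. So $k=k'$ and, after renumbering, $P_j^\pm$ goes to $P_j'^\pm$.

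Prolong the image of $L_p$ along half-orbits to a path from a point $p'\in P_j'^+$ to $P_j'^-$. This family agrees with $L'_{p'}$ near the left end, where both are segments of left orbits. By the identity principle,
\begin{equation}\label{lavaurs}
\text{the image of $L_p$ is $L'_{p'}$ for every }p\in P_j^+ .
\end{equation}

Let $\Sigma_j$ be the fiber of the weak tube on the ray $\arg t=2\pi j$. Horizontal paths going right identify $\Sigma_j$, along a deep family, with the space of right orbits through that ray. So $\phi$ induces matchings $\Sigma_j\to\Sigma_j'$.

Consider the orbit segment of the weak tube from $s\in\Sigma_j$ to $\Sigma_{j+1}$. Prolong its two ends by these horizontal paths, and then along right orbits to $P_j^+$ and $P_j^-$. By Lemma \ref{sector}, the result is some $L_p$. The same holds for $\F'$. So \eqref{lavaurs} shows that the image of the orbit segment is the orbit segment from $\Sigma_j'$ to $\Sigma_{j+1}'$. By Remark \ref{suspension} the weak tubes are matched. Properties (R1) and (R2) hold by construction.
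\end{proof}

\section{Crossing a hyperbolic component}\label{crosshyp}

The first lemma straightens fibers by sliding them along orbits. This is the operation called redressing in \cite{R2}.

\begin{lem}\label{redress}
Suppose that a matching $\phi:T\to T'$ of tubes preserves oriented orbits and fiber classes. Then sliding along orbits turns it into a matching $\psi:\Sigma\to\Sigma'$ of fibers, for which the image of one turn is one turn.
\end{lem}

\begin{proof}
Let $\vartheta$ and $\vartheta'$ be the angles along the cores. Since $\phi$ preserves $\det$, it preserves their cohomology classes. Lift $\phi$ to the cyclic covers on which $\vartheta$ and $\vartheta'$ are real functions, with $\Sigma=\{\vartheta=0\}$ and $\Sigma'=\{\vartheta'=0\}$. The lift commutes with the deck translations.

Let $Q'$ be the boundary torus of a small neighborhood of the core of $T'$. On the compact set $\phi^{-1}(Q')$ we have $|\vartheta'\circ\phi-\vartheta|\le C$ for some $C$. If $s\in\Sigma$ is close to the core, its orbit misses $\phi^{-1}(Q')$ while $|\vartheta|\le C$. So the orbit of $\phi(s)$ can reach $Q'$ forwards only where $\vartheta'>0$, and backwards only where $\vartheta'<0$. It therefore meets $\Sigma'$, at a unique point $\psi(s)$, before it reaches $Q'$.

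As $Q'$ is arbitrary, the sliding paths form a deep family. The same construction for $\phi^{-1}$ gives the inverse of $\psi$, and equivariance gives the last assertion.
\end{proof}

\begin{lem}\label{hypend}
Let $\phi:\T\to\T'$ be a matching of strings. Suppose that $\T$ has no strong end, and has a hyperbolic end with fiber class $e$. Then $\T'$ has a hyperbolic end with fiber class $\phi_*e$.
\end{lem}

\begin{proof}
By Lemmas \ref{strong} and \ref{tree}(c), $\T'$ has no strong end and no cap end. Let $T$ be the tube of $\T$ on the hyperbolic component $D$, and let $\Sigma$ be a fiber of $T$. Let $G$ be the fundamental group of $O_D$ based at $\Sigma$, and let $G_0$ be the subgroup generated by the core of $T$.

Take $g\in G\setminus G_0$. By Lemma \ref{tree}(b) and (F1), there is a representative $T_1$ of $T$ such that, for $s$ close to the core, $g_s$ is not homotopic to an orbit segment of $T_1$. Choose $U'$ so thin that Lemma \ref{push} pushes paths of $W'$ into $\phi(T_1)$. Then the image of $g_s$ is not homotopic into $W'$.

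Proposition \ref{key}(b) now gives paths in $W'$ from $\phi(s)$ to $\chi(s)$, where $\chi$ is a covering of a fiber of a boundary tube $T'$ of $N'$. This tube lies in a corridor of $\T'$. If it did not belong to $\T'$, its own string would have a strong end facing $\T'$. We could then take $\chi(s)$ on the transport of a left orbit, contradicting Remark \ref{halfplane}. So $T'$ belongs to $\T'$. By Remark \ref{loops}, $\phi_*e$ is $\deg\chi$ times the fiber class of $T'$. The degree is positive and $\phi_*e$ is primitive, so $\deg\chi=1$.
\end{proof}

\begin{prop}\label{stepB}
Suppose that two routes correspond and that $\T_n$ ends on a hyperbolic component $D$. Then $\T_n'$ ends on a hyperbolic component $D'$, and the terminal classes correspond. There are a matching $\psi$ of fibers and an orientation preserving homeomorphism $F$ between the orbifolds of $D$ and $D'$ such that the image of $g_s$ is $(F_*g)_{\psi(s)}$ for all $g\in\pi_1(O_D)$. The routes prolonged through any other puncture $q$ and through $F(q)$ correspond.
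\end{prop}

\begin{proof}
The first assertion follows from Lemma \ref{hypend}. The end that it provides is not the first end of $\T_n'$, because the initial classes already correspond. Lemma \ref{redress} gives $\psi:\Sigma\to\Sigma'$.

Keep the notation $G\supset G_0$. By Proposition \ref{key}(c), the image of $g_s$ is $\theta(g)_{\psi(s)}$ for some $\theta(g)\in G'$. This element is unique by Lemma \ref{tree}(b). So $\theta$ is a homomorphism, and the same construction for $h^{-1}$ gives its inverse. By Lemma \ref{redress}, $\theta(G_0)=G_0'$.

Realize $G$ and $G'$ as Fuchsian groups of finite covolume. Then $G/G_0$ and $G'/G_0'$ are dense sets of cusps in the circle at infinity.

\medskip
\noindent\emph{Assertion. The bijection $G/G_0\to G'/G_0'$ induced by $\theta$ preserves the cyclic order.}
\medskip

Take $g_1,\dots,g_4$ in distinct cosets, and $s\in\Sigma$ close to $D$. Prolong $(g_i)_s$ by the path of (R2) to the tube around $S$. Then prolong it along $S$ to a point close to a fixed point of $S$ just outside $K$. Call the result $\lambda_i$. The paths $\lambda_1^{-1}\lambda_2$ and $\lambda_3^{-1}\lambda_4$, lifted through $s$ to the universal cover of the leaf, have an algebraic intersection number $I$.

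Apply Lemma \ref{tree} with $K$ slightly enlarged. The four prolongations lie behind four distinct boundary lines of the $N$-piece of $s$. So $I$ is the intersection number of the geodesics joining the corresponding pairs of cusps.

By (F1), $h$ preserves $I$. By (R2), $h(\lambda_i)$ can be deformed into $\theta(g_i)_{\psi(s)}$ followed by a prolongation of the same kind. The deformation takes place close to $Z'$, so it avoids the four endpoints and does not change $I$. Thus $I$ is also the intersection number of the geodesics determined by the cosets $\theta(g_i)G_0'$. These numbers determine the cyclic order, and the Assertion follows.

\medskip
The bijection therefore extends to a $\theta$-equivariant orientation preserving homeomorphism of the circle. Its conformally natural extension to the disc \cite{DE} is an equivariant homeomorphism, and descends to $F$.

Finally, $\theta$ takes a positive loop around $q$ to a positive loop around $F(q)$. Carry $\psi$ to the tubes at these punctures along the tails of the two loops, and apply Remark \ref{suspension}. Properties (R1) and (R2) hold by construction.
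\end{proof}

\section{Proof of Theorems \ref{main} and \ref{second}}\label{proofs}

By Propositions \ref{stepA} and \ref{stepB} and induction, every route of $\F$ corresponds to a route of $\F'$, and conversely.

\subsection{Proof of Theorem \ref{second}}
By Lemma \ref{outgoing}, every hyperbolic component $D$ is the end of a route. Proposition \ref{stepB} gives $D'$, $F$ and $\psi$. Comparing the final points of $g_s$ and of its image shows that $\psi$ conjugates the holonomies. Now apply the construction to $h^{-1}$ and $D'$, along any route, and let $D''$ be the result. The two matchings give a deep transverse family between fibers of $D$ and $D''$. So $D''=D$ by Proposition \ref{key}(c). By symmetry, $D\mapsto D'$ is a well defined bijection. \qed

\subsection{Proof of Theorem \ref{main}}
Let $r$ and $r'$ be the numbers of singular points on $E_1$ and $E_1'$ after one blow up. Both are positive. If $r=r'=1$, the fundamental groups are trivial and there is nothing to prove. So by symmetry we may assume $r\ge2$.

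Read an outgoing path from $E_1$ backwards. We get a route $(\T_i)$ from a separatrix $S$ whose last string has a tube around $E_1$, with fiber class $e$. Let $(\T_i')$ be the corresponding route, and put $e'=\phi_*e$. Let $m$ be the common multiplicity of $S$ and $S'$, and let $\ell$ be as in the proof of Proposition \ref{stepA}.

On the fiber class of a component of $E$, the value of $\ell$ is the intersection number of $S$ with the blow down of a fiber. So it is at least $m$. It equals $m$ for $E_1$, and exceeds $m$ for the components lying over the tangent direction of $S$, in particular for those between $S$ and $E_1$. On the fiber class of $S$ it equals $1$. Hence:
\begin{itemize}
\item[$(*)$] Let $v$ be a primitive class in the cone spanned by the fiber classes of two consecutive curves on the way from $S$ to $E_1$. If $v$ is not the class of $S$ or of $E_1$, then $\ell(v)>m$.
\end{itemize}

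\medskip
\noindent\emph{Assertion 1. If a curve $C'$ carrying a tube of $\T_n'$ has fiber class $e'$, then $C'=E_1'$.}
\medskip

Consider a component of $E'$ that the route meets before $C'$. By (R1), its class corresponds to a class $v$ to which $(*)$ applies. So that component is not $E_1'$. Therefore $C'$ is $E_1'$ or lies over the tangent direction of $S'$. The second case is excluded by $\ell(e')=m$.

\medskip
If $r\ge3$, then $E_1$ is hyperbolic and has no cone points. The theorem follows from Proposition \ref{stepB} and Assertion 1.

Suppose now that $r=2$, so that $E_1$ is annular. Let $e_0',\dots,e_q'$ be the classes of $\T_n'$, together with $e_{q+1}'$ when it is defined. The map $\phi_*$ preserves initial classes and $\det$, so it preserves the angular order.

\medskip
\noindent\emph{Assertion 2. We have $e'=e_i'$ for some $i\le q$.}
\medskip

Suppose first that $e_i'<e'<e_{i+1}'$. Then $\ell(e')\ge\ell(e_i')+\ell(e_{i+1}')$, and both terms are non-negative. If $e_i'$ is the class of $S'$, the sum is at least $1+m$. Otherwise $\ell(e_i')>m$ by $(*)$. Both cases contradict $\ell(e')=m$.

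So, if the Assertion fails, then $e'>e_q'$, and $e'\ge e_{q+1}'$ when the latter is defined. We exclude each kind of last end of $\T_n'$.

\emph{Cap.} By Lemma \ref{tree}(c), $\T_n$ would have a cap end. But it has at least two tubes.

\emph{Free.} Here $\ell(e_q')=0$, whereas $\ell$ is positive between $e_0$ and $e$.

\emph{Hyperbolic or strong.} Apply Lemma \ref{hypend} or Lemma \ref{strong} to $\phi^{-1}$. The last end of $\T_n$ is of the same kind, and the terminal classes correspond. (The sign in Lemma \ref{strong} is $+$, because both classes satisfy $\det(e_0,\cdot)>0$.) So the terminal class of $\T_n$ is at most $e$. This is impossible, as $E_1$ is annular.

\emph{Nodal.} Arbitrarily close to the core, $\T_n'$ has compact invariant sets on which the orbits have an asymptotic homological direction $v'$ with $e_q'<v'\le e_{q+1}'\leq e'$. So $\T_n$ has such sets with a direction $v\le e$. But on a tube around $E_1$ the angle increases along the orbits, which gives $\det(e,v)>0$.

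\emph{Weak.} Continue from the strong separatrix of this saddle-node along an outgoing path to a separatrix $S_2'$. Read backwards, this is a route whose last end is strong, with terminal class homologous to $e_q'$ off $Z'$. Take the corresponding route of $\F$, from $S_2=h^{-1}(S_2')$. By Lemma \ref{strong}, it stops at the strong side of a saddle-node $z$, and the terminal classes correspond up to sign.

Define $\ell_2$ from $S_2$ as $\ell$ was defined from $S$. For adjacent curves $D,C$ of $E\cup S\cup S_2$, with fiber classes $e_D,e_C$, put
\[
\delta(D,C)=\ell(e_D)\,\ell_2(e_C)-\ell(e_C)\,\ell_2(e_D).
\]
For $D\subset E$, both $\ell$ and $\ell_2$ vanish on $(D^2)e_D+\sum_Ce_C$. So $\sum_C\delta(D,C)=0$. On a tree, this forces $\delta$ to vanish off the chain joining $S$ to $S_2$, and to be a positive constant along that chain. Thus $\ell$ and $\ell_2$ are independent exactly on the tubes of the chain, and $\ell_2/\ell$ increases strictly along it. The same holds for $\F'$.

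Matchings preserve $\ell$ and $\ell_2$. So $\T_n$ and $z$ lie on the chain, and the weak separatrix of $z$ is on the side of $S$. This weak separatrix has the same ratio $\ell_2/\ell$ as $\phi_*^{-1}e_q'$, and $e_0\le\phi_*^{-1}e_q'<e$. It is therefore one of the curves of $\T_n$ before $E_1$, and $z$ is the next point of the chain. But that point is a saddle. This proves Assertion 2.

\medskip
By the two assertions, $E_1'$ carries a tube of $\T_n'$ with fiber class $e'$. It is not a cap, by Lemma \ref{tree}(c). It is not hyperbolic, by the case already treated applied to $h^{-1}$. So $r'=2$. Both fundamental groups are infinite cyclic, and Lemma \ref{redress} conjugates the holonomies of their generators. \qed

\subsection{Proof of Corollary \ref{rigid}}
An orientation preserving topological conjugacy between non-solvable subgroups of $\operatorname{Diff}(\C,0)$ is holomorphic, by the theorem of Shcherbakov and Nakai \cite{Na}. So $\psi$ is holomorphic.

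Let $f$ and $f'$ be reduced equations of $S$ and $S'$. Let $g$ be a positive loop around a singular point $p\in E_1$ other than the tangent direction of $S$. Then, after one blow up,
\[
\CS(E_1,p)=\lim_{s\to0}\frac1{2\pi i\,m}\int_{g_s}\frac{df}{f}.
\]
The function $(f'\circ h)/f$ has a continuous logarithm off $S$. Continuing it along the paths $\eta_s$ gives a logarithm $v(s)$ of $f'(\psi(s))/f(s)$, and $v$ extends holomorphically to $s=0$. The integrals for $g$ and $F_*g$ differ by $v(H_\F(g)(s))-v(s)$, which tends to $0$. The point $F(p)$ is not the tangent direction of $S'$, so the indices at $p$ and $F(p)$ agree. The index formula takes care of the remaining point. \qed

\section{Proof of Proposition \ref{key}}\label{walls}

The tree of Lemma \ref{tree} is not constant in a family. Two half-orbits joined by a path $L_p$ lie on different lines for some $p$ and on one line for others, so $N$-pieces can merge. We will attach to each path a finite set of arcs that is not affected by this.

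\subsection{Families homotopic into $W$}

\begin{lem}\label{twist}
Proposition \ref{key}(c) holds for families homotopic into $W$. In this case the fixed path lies in a boundary circle.
\end{lem}

\begin{proof}
Let $T$ be the tube of the initial points. Suppose first that its string has a strong end. Choose a curve of parameters tending to the puncture along which the initial point lies on the transport of a left orbit. By Remark \ref{halfplane}, at one parameter of this curve the path is the lift of a path $c$ in the core. The path $c$ lifts all along the curve, because left orbits are complete. It also lifts near the puncture. The identity principle gives the result.

Otherwise the paths lie in the corridor of $T$. If the far end of the corridor is hyperbolic, its fiber class is independent of that of $T$, by negative definiteness. So Remark \ref{loops} shows that the final points also lie in $T$. By Lemma \ref{push}, each path is homotopic to the lift of a path in the core. The class of the latter is locally constant, since $T$ is homotopy equivalent to the corridor.
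\end{proof}

\subsection{The plaques of a path}
From now on, \emph{close} means as close as we wish, provided the given paths lie in a small enough neighborhood of $Z$. The lines of $\widetilde L$ lying over exits are called \emph{exit lines}.

Every bar $b$ over $D$ can be prolonged at both ends along the chosen outgoing path. We use transports, lifts of paths of bounded length, and horizontal paths going right at the saddle-nodes. At the end we follow the separatrix until we are outside $\overline U$. If $\varepsilon$ is small, this is possible for all bars in $N$. The prolongations have three properties:
\begin{itemize}
\item they do not return over $O_D$;
\item they tend to the union of $E$ and the members of $\Sep$ as $b$ tends to $E$;
\item for bars whose height is bounded below, they have bounded length and lie in a compact subset of $B\setminus K$.
\end{itemize}
Stop each prolongation when it first leaves $U$. For a bar $b$ in an $N$-piece $C$, this gives a proper curve $\hat b$ in the plane $\widetilde L$ that meets $C$ only in $b$.

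Let $\gamma$ be a path in $\widetilde L$. A \emph{plaque of $\gamma$} is a plaque that meets $\gamma$, or is adjacent to a bar separating two points of $\gamma$ in an $N$-piece.

\begin{lem}\label{plaques}
Let $\gamma$ be close to $Z$.
\begin{enumerate}
\item[(a)] The segment between two points of $\gamma$ on an exit line lies in plaques of $\gamma$. Any two points of $\gamma$ in an $N$-piece are joined, in that piece, through plaques of $\gamma$ and segments of non-exit lines.
\item[(b)] The plaques of $\gamma$ are close to $E$, and their union with $\gamma$ is connected.
\item[(c)] In a continuous family of such paths, the number of plaques is locally bounded.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Every bar with an end inside the segment separates the two points, and each exit side of a tile contains an end of a bar. This gives the first statement. For the second, note that the bars cut $\widetilde O_D$ into single tiles and strips of tiles along non-exit lines.

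(b) Suppose that $b$ separates two points of $\gamma$ in $C$. A path in $C$ between them has intersection number $\pm1$ with the proper curve $\hat b$. So $\gamma$ meets $\hat b$. By the third property above, $b$ is close to $E$. Next, replace the excursions of $\gamma$ outside $C$ by segments of boundary lines. The new path meets $b$. So $b$ meets $\gamma$ or has an end on a segment as in (a), which proves connectedness.

(c) Paths near a path lying in a member of $\Sep$ miss $N$. Near any other parameter, the paths lie in a compact set disjoint from $E$ and from the members of $\Sep$. By the second property, the bars $b$ for which $\hat b$ meets one of the paths have height bounded below. By the third, they are reached from the initial point by paths of bounded length in a fixed compact set. Covering that set by finitely many flow boxes bounds the number of their homotopy classes in $B$. By (b) and (F1), this bounds the number of separating bars in $\widetilde L$. The number of plaques that meet the path is clearly bounded too.
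\end{proof}

\subsection{Walls}
Uniformize each hyperbolic component as $\mathbb H/G$, with finite area. The cusps over the exit are dense at infinity. So every geodesic is crossed transversally by a geodesic joining two such cusps, and this is an open condition. The unit tangent bundle over the complement of cusp neighborhoods is compact. We can therefore choose finitely many $G$-orbits of geodesics joining exit cusps, and a constant $R_0$, with the following property:
\begin{itemize}
\item[$(**)$] For every geodesic, and every point of it outside the horoballs, some chosen geodesic crosses it and passes within distance $R_0$ of that point.
\end{itemize}
Shrink the horoballs so that each chosen geodesic meets only the two at its ends. Then $(**)$ still holds, with a larger $R_0$. Identify $\widetilde O_D$ equivariantly with the complement of the open horoballs. The truncated geodesics, and their lifts to $N$-pieces, are called \emph{walls}. They have bounded length and miss the non-exit lines.

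Let $\gamma$ be a path close to $Z$ with ends in tubes. Move its ends slightly, so that they lie in the interior of $W$. A wall, together with the two exit lines at its ends, divides $\widetilde L$ into four regions, two of which are adjacent to the wall. We say that the wall \emph{separates} $\gamma$ if these two regions each contain one end of $\gamma$.

Equivalently, the wall lies in an $N$-piece $C$ that is between the ends of $\gamma$ in the tree of pieces, and it crosses the geodesic $\Gamma_C$ defined as follows. The path in the tree enters and leaves $C$ through two boundary lines, and $\Gamma_C$ joins their cusps.

\begin{lem}\label{cover}
Every chosen geodesic that crosses some $\Gamma_C$ lifts to a separating wall in $C$, and this wall is close to $E$. In a family of paths close to $Z$, the separating walls form a finite covering of the parameter space.
\end{lem}

\begin{proof}
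The path $\gamma$ meets both boundary lines of $C$ that define $\Gamma_C$. Join two such points as in Lemma \ref{plaques}(a). A chosen geodesic that crosses $\Gamma_C$ meets the development of this path, and it cannot do so on a non-exit line. So it meets the tile of a plaque of $\gamma$. That plaque is close to $E$ and the wall has bounded length. Hence the wall lifts to $C$ and is close to $E$.

Now consider a family $\gamma_a$ near a parameter $a_0$. By Lemma \ref{plaques}(b) and (c), each separating wall is joined to $\gamma_a$ through a bounded number of plaques close to $E$. So all separating walls are continuations of finitely many walls at $a_0$. These continuations stay distinct, by (F1) and (F2). It remains to show that, for each continuation $\omega_a$, the property of separating $\gamma_a$ is locally constant.

Join an end of $\gamma_a$ to $\omega_a$ by a path close to $Z$ that varies continuously and is in general position. Prolong it along $\omega_a$ so that it also visits both ends of the wall. The region containing the end of $\gamma_a$ is determined by the first point where this path meets $\omega_a$ or one of the four half-lines issuing from its ends. The crossings of the path with the boundary tubes of $N$ vary continuously. So it suffices to see that a given crossing lies on a given half-line either for all $a$ near $a_0$ or for none.

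This condition is open, because compact segments persist. It is also closed. Indeed, by Lemma \ref{plaques}, the segments from the end of the wall to the crossing have bounded length and are close to $E$. So a subsequence of them converges to a segment in $N$. By (F2) and (F1), the limit ends at the given crossing in $\widetilde L$. The same argument applies to crossings with $\omega_a$ itself.
\end{proof}

\subsection{End of the proof}
By $(**)$ and Lemma \ref{cover}, a path close to $Z$ is homotopic into $W$ if and only if no wall separates it. This proves (a).

For (b), restrict to a small punctured disc. Pass to a connected finite cover on which the separating walls are continuous sections. Fix a parameter $s_0$. In each $N$-piece between the ends of $\gamma_{s_0}$, take the part of $\Gamma_C$ between the two horoballs at its ends, and replace its excursions into other horoballs by boundary segments. By $(**)$ and Lemmas \ref{cover} and \ref{tree}(b), this path lifts to $C$.

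Thus $\gamma_{s_0}$ is homotopic to a product of paths of two kinds: paths in $W$, and lifts of paths of length at most $1$ in the orbifolds $O_D$. Each subdivision point is joined to a separating wall by the lift of a path whose length is bounded independently of $s_0$. The walls are close to $E$, so these lifts exist for every parameter. Hence each subdivision point continues to a map into a fixed fiber, and $\gamma_s$ splits into a product of deep transverse families.

A factor of the second kind remains the lift of the same short path, by the identity principle. A factor of the first kind remains homotopic into $W$, by (a). Call the first and last of these $\alpha_s$ and $\beta_s$. By Lemma \ref{twist}, all the others are lifts of fixed boundary paths near the puncture. So on the finite cover we obtain
\[
\gamma_s=\alpha_s\cdot c_{\chi(s)}\cdot\beta_s
\]
for a fixed path $c$ in one $O_D$.

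Since $\gamma_s$ is not homotopic into $W$, the path $c$ joins two distinct boundary lines of $\widetilde O_D$. Two points of the cover over the same parameter give two lifts of $c$ in the same $N$-piece, joining the same two lines. Their developments differ by an element of $G$ that fixes two cusps, and this element is trivial. So the decomposition descends to the punctured disc, which proves (b).

For (c), apply Lemma \ref{twist} to the family itself if it is homotopic into $W$, and otherwise to the families $\alpha_s$ and $\beta_s$ given by (b). \qed

\end{document}
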